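\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\allowdisplaybreaks

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
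\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Scattering matrix for the quantum second Painlev\'e equation]
{Exact scattering matrix of the Schr\"odinger equation for the quantum
second Painlev\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation for the quantum second Painlev\'e
equation, which describes a quartic oscillator driven from a single well to
a double well, together with its $N$-particle extension of Calogero type.
For every Planck constant $\hbar>0$, every real asymmetry and every positive
coupling, we prove asymptotic completeness. We show that, for a suitable
choice of the phases of the asymptotic states, the scattering matrix is
given by the multivariable Al-Salam--Carlitz polynomials with
$q=e^{-2\pi\hbar}$. This determines all transition probabilities.
\end{abstract}

\maketitle

\section{Introduction}

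Canonical quantization of the Painlev\'e Hamiltonians leads to
time-dependent Schr\"odinger equations. Nagoya \cite{N} showed that they
have polynomial solutions, given by hypergeometric integrals, when one
parameter is a nonnegative integer multiple of the Planck constant. He also
related these solutions to the confluent KZ equations of \cite{JNS}.
Mobasheramini and Bertola \cite{MB} extended the integrals to the
quantization of Takasaki's many-particle Painlev\'e systems \cite{T}. At a
special value of the Planck constant, further solutions come from the
isomonodromic linear problems \cite{Su}, \cite{ZZ}.

All of these are particular solutions. The classical Painlev\'e equations
are solvable in a much stronger sense: the asymptotics of a \emph{general}
solution in different directions are related by explicit connection
formulas. We prove a formula of this kind for the quantum second Painlev\'e
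equation. It covers all square integrable solutions and any number of
particles.

Let $N\ge1$, $\hbar>0$, $k>0$ and $\beta\in\R$, and write $\ii=\sqrt{-1}$.
Our equation is
\begin{equation}\label{eq sch}
\ii\hbar\frac{\partial}{\partial t}\Psi=\widehat H(t)\Psi\qquad(t\in\R),
\end{equation}
where
\begin{equation}\label{eq H}
\widehat H(t)=-\frac{\hbar^2}{2}\Bigl(\sum_{j=1}^N\partial_j^2
+2k\sum_{j<l}\frac{\partial_j-\partial_l}{x_j-x_l}\Bigr)
+\sum_{j=1}^N\Bigl(\frac{x_j^4}{2}-\frac{tx_j^2}{2}-\beta x_j\Bigr).
\end{equation}
It is posed in the subspace $\cH$ of symmetric functions in
$\cK=L^2(\R^N,\prod_{j<l}|x_j-x_l|^{2k}dx)$. Conjugation by
$\prod_{j<l}|x_j-x_l|^k$ turns the first order terms into the Calogero
potential $\sum_{j<l}\hbar^2k(k-1)(x_j-x_l)^{-2}$.

For $N=1$ this is the equation of type II in \cite{N}. Indeed, denote the
quantities $\hbar,a,x$ of that paper by $\hbar_0,a_0,x_0$. One puts
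$\hbar_0=-\ii\hbar$, $x_0=\ii x_1$, $\beta=\ii(a_0+\hbar_0-1/2)$ and divides
the unknown function by $\exp((x_0^3/3+tx_0/2-t^3/24)/\hbar_0)$.

Let $\Lambda_n$ be the set of partitions with at most $n$ parts. As
$t\to-\infty$ the potential has one narrow well. Its harmonic approximation
has eigenfunctions $\Phi^-_\la(t)$, $\la\in\Lambda_N$, built from Jack
polynomials. As $t\to+\infty$ there are two wells, near $\pm\sqrt{t/2}$. The
corresponding states $\Phi^+_\mu(t)$ are labelled by
\[
\mu=(\mu^+,\mu^-)\in\mathrm{M}=\bigsqcup_{n=0}^N\Lambda_n\times\Lambda_{N-n},
\]
where $n$ is the number of particles in the right well (see Definition
\ref{def states}). Set
\[
q=e^{-2\pi\hbar},\qquad \tau=q^k,\qquad a=-e^{-2\pi\beta}.
\]
For $\la\in\Lambda_n$ and $\mu\in\mathrm M$, set
\[
\ell_j(\la)=\la_j+k(n-j),\qquad
\xi(\la)=\bigl(q^{\ell_j(\la)}\bigr)_{j=1}^n,\qquad
y(\mu)=\bigl(\xi(\mu^+),\,a\,\xi(\mu^-)\bigr)\in\R^N.
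\]
The multivariable Al-Salam--Carlitz polynomials $U^{(a)}_\la(y;q,\tau)$ of
Baker and Forrester \cite{BF} are orthogonal with respect to an explicit
probability measure, which has masses $w(\mu)$ at the points $y(\mu)$ (see
Definition \ref{def ASC}). We denote the orthonormal polynomials by
$\widehat U_\la$.

\begin{thm}\label{thm main}
Let $N\ge1$, $\hbar>0$, $k>0$ and $\beta\in\R$.

{\rm(1)} For $\la\in\Lambda_N$ and $\mu\in\mathrm M$ there are solutions
$\Psi^-_\la$ and $\Psi^+_\mu$ of \eqref{eq sch}, unique up to constant
phases, such that
\[
\lim_{t\to-\infty}\inf_{\theta\in\R}
\|\Psi^-_\la(t)-e^{\ii\theta}\Phi^-_\la(t)\|=0,\qquad
\lim_{t\to+\infty}\inf_{\theta\in\R}
\|\Psi^+_\mu(t)-e^{\ii\theta}\Phi^+_\mu(t)\|=0.
\]
Each of the two families is an orthonormal basis of the space of solutions.

{\rm(2)} The constant phases can be chosen so that, for all $\la$ and $\mu$,
\begin{equation}\label{eq main}
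\langle\Psi^+_\mu,\Psi^-_\la\rangle=\sqrt{w(\mu)}\;\widehat U_\la(y(\mu)).
\end{equation}
\end{thm}

Thus the probability of the transition $\la\to\mu$ is
$w(\mu)\widehat U_\la(y(\mu))^2$. If the system starts in the ground state,
the final distribution is the orthogonality measure $w$ itself. The theorem
does not compare the phases in (2) with a normalization fixed in advance by
explicit dynamical phases.

For one particle we obtain the polynomials $U^{(a)}_n$ of \cite{AC}, which
are defined by $U_0=1$ and
\begin{equation}\label{eq three term}
yU_n=U_{n+1}+(1+a)q^nU_n-aq^{n-1}(1-q^n)U_{n-1}.
\end{equation}
We write $(z_1,\dots,z_r;q)_n=\prod_{j=1}^r\prod_{0\le m<n}(1-z_jq^m)$.

\begin{cor}\label{cor}
{\rm(1)} Let $N=1$. The probability that the $n$-th level of the single well
goes to the $m$-th level of the right (resp.\ left) well is
\[
|y|\,\frac{(qy,qy/a;q)_\infty}{(q,a,q/a;q)_\infty}\,
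\frac{U^{(a)}_n(y;q)^2}{(-a)^nq^{n(n-1)/2}(q;q)_n},
\qquad y=q^m\quad(\text{resp.\ } y=aq^m).
\]

{\rm(2)} For any $N$, the probability that the ground state goes to the
lowest state with all particles in the right well is
\[
\prod_{j=0}^{N-1}\prod_{m=0}^{\infty}
\frac{1}{1+e^{-2\pi(\beta+m\hbar-jk\hbar)}}.
\]
\end{cor}

Formula \eqref{eq main} quantizes a connection formula of Its and Kapaev
\cite{IK}. Take $\beta=0$, put $I_-=\hbar n$ and $I_+=\hbar m$, and formally
replace the shifts of $n$ by $e^{\pm\ii\theta}$ in the orthonormal form of
\eqref{eq three term}. The result is
\[
\pm e^{-2\pi I_+}=2\sqrt{e^{-2\pi I_-}(1-e^{-2\pi I_-})}\,\cos\theta,
\]
which is their relation between the adiabatic invariants of $x''=tx-2x^3$.
That relation and its classical multicomponent versions \cite{Si} govern the
passage through a symmetry breaking transition in the semiclassical
approximation \cite{IT}, \cite{TSCS}. As far as we know, the exact quantum
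probabilities are new even for $N=1$ and $\beta=0$.

Theorem \ref{thm main} follows from the existence of a first integral. Let
$e_1(y)=y_1+\dots+y_N$, and let $(\sJ_{\nu\la})$ be the matrix of
multiplication by $e_1$ in the basis $\widehat U_\la$.

\begin{thm}\label{thm integral}
There are bounded self-adjoint operators $J(t)$ on $\cH$ which map solutions
of \eqref{eq sch} to solutions and have the following properties.

{\rm(1)} For every $d$ there are real functions $\vartheta_\la(t)$ such that
\[
\langle\Phi^-_\nu(t),J(t)\Phi^-_\la(t)\rangle
=e^{\ii(\vartheta_\nu(t)-\vartheta_\la(t))}\sJ_{\nu\la}+o(1)
\qquad(t\to-\infty,\ |\la|,|\nu|\le d).
\]

{\rm(2)} For every $\mu$, we have
$\|J(t)\Phi^+_\mu(t)-e_1(y(\mu))\Phi^+_\mu(t)\|\to0$ as $t\to+\infty$.
\end{thm}

We obtain $J(t)$ from the Lax pair of Flaschka and Newell \cite{FN}.
Bertola, Cafasso and Rubtsov \cite{BCR} used this pair with noncommuting
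entries for the Calogero--Painlev\'e system, and related its Stokes
operators to a quantized monodromy manifold. An algebraic link between
quantized monodromy manifolds and the $q$-Askey scheme was found by Mazzocco
\cite{Maz}. Quantum Stokes matrices at poles of higher order are studied by
Xu \cite{X}. The idea of solving a time-dependent quantum problem by means
of a second, compatible, Schr\"odinger equation is taken from \cite{SYCPS}.
Our contribution is to realize one monodromy operator on $\cH$, by inserting
Dunkl operators into the Lax pair, and to compute it at both ends of the
time axis.

The paper has two further sections. In section 2, we construct the solutions
$\Psi^\pm$ and deduce Theorem \ref{thm main} from Theorem
\ref{thm integral}. In section 3, we define $J(t)$ and reduce its
asymptotics to finite-dimensional equations of KZ type.

\section{Connection formula}

In this section, we define the objects in \eqref{eq main} and prove that
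formula, assuming Theorem \ref{thm integral}. Inner products are linear in
the second argument. For Dunkl operators and generalized Hermite functions
we refer to \cite{DX}.

Let $s_{jl}\in\mathfrak S_N$ be the transpositions. The Dunkl operators
\[
p_j=-\ii\hbar\Bigl(\partial_j+k\sum_{l\ne j}\frac{1-s_{jl}}{x_j-x_l}\Bigr)
\]
commute, and they are symmetric in $\cK$ on the Schwartz space. We extend
\eqref{eq H} to $\cK$ by
$\widehat H=\sum_j(p_j^2/2+x_j^4/2-tx_j^2/2-\beta x_j)$. Then
\begin{equation}\label{eq heis}
\frac{\ii}{\hbar}[\widehat H,x_j]=p_j,\qquad
\frac{\ii}{\hbar}[\widehat H,p_j]=tx_j-2x_j^3+\beta .
\end{equation}
Give $x_j$ the weight $1$ and $p_j$ the weight $2$. Put
$\sL=1+\sum_j(p_j^2+x_j^4)$ and $\cS=\bigcap_n\operatorname{Dom}(\sL^n)$.

\begin{lem}\label{lem prop}
Let $K(r)$ be a symmetric operator on $\cK$ or $\cK\otimes\C^2$ which is the
sum of a real multiple of $\sL$ and a polynomial of weight at most $2$, with
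coefficients smooth in $r$. Then $\ii\partial_r\psi=K\psi$ has a unitary
propagator which preserves $\cS$. If $\psi$ is a solution and $\phi$ is a
$C^1$ curve in $\cS$, then
\begin{equation}\label{eq duhamel}
\|\psi(r_1)-\phi(r_1)\|\le\|\psi(r_0)-\phi(r_0)\|
+\Bigl|\int_{r_0}^{r_1}\|(\ii\partial_r-K)\phi\|\,dr\Bigr| .
\end{equation}
\end{lem}

\begin{proof}
Since $[x_j,p_l]\in\C[\mathfrak S_N]$, a commutator lowers the total weight
by $3$, and the argument for the ordinary quartic oscillator applies. Let
$\|\psi\|_n$ be the sum of $\|M\psi\|$ over the monomials $M$ of weight at
most $n$. Apply the inequality
$\|\psi\|_2^2\le c\langle\psi,\sL\psi\rangle$ to $M\psi$ and commute $M$
with $\sL$. By induction, $\|\psi\|_{n+4}\le c_n\|\sL\psi\|_n$. This extends
to weak solutions in $\cK$ by regularization with radial cut-off functions
of $x$ and of $p$. Hence $\sL$ is essentially self-adjoint on the Schwartz
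space, and $\|\sL^n\psi\|$ is equivalent to $\|\psi\|_{4n}$.

The commutator $[\sL^n,K]$ has weight less than $4n$. So the solutions for
the bounded Hamiltonians $(1+\delta\sL)^{-1}K(1+\delta\sL)^{-1}$ satisfy
$|\partial_r\|\sL^n\psi\||\le c_n\|\sL^n\psi\|$, uniformly in $\delta>0$ and
locally uniformly in $r$. Letting $\delta\to0$ gives the propagator. The
inequality \eqref{eq duhamel} follows from Duhamel's formula.
\end{proof}

Let $\cF$ be the space of functions of $(\ve,\eta)\in\{\pm1\}^N\times\R^N$
which, for each $\ve$, are polynomials in $\eta$ times $e^{-|\eta|^2/2}$.
Its inner product is defined by the weight
$\prod_{j<l,\,\ve_j=\ve_l}|\eta_j-\eta_l|^{2k}$. The group $\mathfrak S_N$
permutes the pairs $(\ve_j,\eta_j)$. Set
\[
\nabla_j=\frac{\partial}{\partial\eta_j}
+k\sum_{l\ne j,\ \ve_l=\ve_j}\frac{1-s_{jl}}{\eta_j-\eta_l},\qquad
b_j=\frac{\eta_j+\nabla_j}{\sqrt2},\qquad
b_j^*=\frac{\eta_j-\nabla_j}{\sqrt2}.
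\]
For $\mu\in\Lambda_n\times\Lambda_{N-n}$, let $h_\mu\in\cF$ be the symmetric
unit vector which is supported on the $\ve$ with $n$ plus signs and which,
for $\ve=(1,\dots,1,-1,\dots,-1)$, is a positive multiple of
\[
P^{(1/k)}_{\mu^+}(b_1^*,\dots,b_n^*)\,
P^{(1/k)}_{\mu^-}(b_{n+1}^*,\dots,b_N^*)\,e^{-|\eta|^2/2}.
\]
Here $P^{(1/k)}$ are the Jack polynomials. The $h_\mu$ form an orthonormal
basis of the symmetric square integrable functions. They are eigenvectors of
$\sN=\sum_jb_j^*b_j$, with eigenvalues $|\mu^+|+|\mu^-|$. We regard
$\Lambda_N$ as the part $n=N$ of $\mathrm M$.

\begin{dfn}\label{def states}
For $t<0$, put $\omega=\sqrt{-t}$, $\Omega=\omega^{3/2}$ and $\chi=1$. Let
$\Theta_t$ be the isometry from the functions supported on
$\ve=(1,\dots,1)$ to $\cK$ given by the rescaling
$x_j=\sqrt{\hbar/\omega}\,\eta_j$.

For large $t>0$, put $\omega=\sqrt{2t}$, $\Omega=\omega^{3/2}$ and
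$\chi=\chi_0(|\eta|^2/\Omega)$, where $\chi_0$ is a fixed smooth function of
compact support which equals $1$ near $0$. For $f$ with support in that of
$\chi$, set
\[
(\Theta_tf)(x)=c\prod_{j<l,\ \ve_j\ne\ve_l}|x_j-x_l|^{-k}f(\ve,\eta),\qquad
x_j=\ve_j\Bigl(\frac\omega2+\sqrt{\frac\hbar\omega}\,\eta_j\Bigr),\quad
\ve_j=\operatorname{sgn}x_j .
\]
The constant $c>0$, which depends on $t$ and on the number of plus signs, is
chosen so that $\Theta_t$ is isometric.

We define $\Phi^-_\la(t)=\Theta_th_\la$ and
$\Phi^+_\mu(t)=\Theta_t\chi h_\mu$.
\end{dfn}

In what follows, an estimate $O(\cdot)$ for an operator refers to its action
on $\chi f$, where $f$ runs over the unit ball of a fixed finite-dimensional
subspace of $\cF$ or $\cF\otimes\C^2$. Because of the Gaussian factor,
commuting $\chi$ with a polynomial in the $b_j,b_j^*$ produces an error
smaller than any power of $\Omega^{-1}$.

Let $\cU(t,t')$ be the propagator of \eqref{eq sch}. Let $\cF_{n,d}$ be the
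span of the $h_\mu$ with $\mu\in\Lambda_n\times\Lambda_{N-n}$ and
$|\mu^+|+|\mu^-|=d$. For $t\to-\infty$ only $n=N$ is considered. The wave
operators require a logarithmic correction, as in Coulomb scattering
\cite{Do}.

\begin{prop}\label{prop wave}
On each $\cF_{n,d}$ there are Hermitian matrices $K^\pm$ and real functions
$\theta^\pm(t)$ such that the limits
\[
\cW^\pm f=\lim_{t\to\pm\infty}
e^{-\ii\theta^\pm(t)}\,\cU(0,t)\,\Theta_t\,\chi\,|t|^{-\ii K^\pm}f
\]
exist. The maps $\cW^\pm$ are isometric on the sum of these spaces, and
$\cW^-$ has dense range in $\cH$. Both $K^\pm$ and $\cW^\pm f$ are
continuous in $(\hbar,\beta)$.
\end{prop}

\begin{proof}
Substitute $\Psi=\Theta_tf$ into \eqref{eq sch}, with $n$ fixed. For $t>0$
the potential divided by $\hbar$ is, up to a function of $t$,
\[
\sum_j\Bigl(\frac\omega2\eta_j^2
+\frac{\hbar\eta_j^3-\beta\ve_j\eta_j}{\sqrt{\hbar\omega}}
+\frac{\hbar\eta_j^4}{2\omega^2}\Bigr)
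+\sum_{j<l,\ \ve_j\ne\ve_l}
\frac{\hbar k(k-1)}{\omega^2\bigl(1+\sqrt\hbar(\eta_j+\eta_l)/\Omega\bigr)^2}.
\]
For $t<0$ the cubic term and the last sum are absent. The kinetic term
becomes $-\frac\omega2\sum_j\nabla_j^2$. The $t$-derivative of $\Theta_t$
contributes the generator of dilations with a coefficient proportional to
$\omega^{-2}$. For $t>0$ it also contributes $\ii\sum_j\nabla_j$ with a
coefficient proportional to $\omega^{-1/2}$. Take $r=\int_0^t\omega\,dt$,
which is proportional to $\Omega^2$, as the new time. After removing a
scalar phase, we get
\[
\ii\partial_rf=\bigl(\sN+|r|^{-1/2}F_1+|r|^{-1}F_2+O(|r|^{-3/2})\bigr)f .
\]
The operators $F_1,F_2$ are symmetric and change the degree $d$ by a bounded
amount, and $F_1$ changes its parity.

Let $G_1$ be the solution of $[G_1,\sN]=F_1$ with no degree preserving part.
Let $K$ be the degree preserving part of $F_2+F_1G_1$. It is Hermitian,
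because $(F_1G_1)_{dd}=\sum_{d'\ne d}(F_1)_{dd'}(F_1)_{d'd}/(d-d')$. Choose
$G_2$ with $[G_2,\sN]=F_2+F_1G_1-K$. If $\phi$ solves
$\ii\partial_r\phi=(d+K/|r|)\phi$ in $\cF_{n,d}$, then
\[
\chi\,(1+|r|^{-1/2}G_1+|r|^{-1}G_2)\phi
\]
solves the full equation up to $O(|r|^{-3/2})$. By \eqref{eq duhamel}, the
limits exist with $K^\pm=\pm\frac32K$, locally uniformly in $(\hbar,\beta)$.
The propagator is strongly continuous in $(\hbar,\beta)$, again by
\eqref{eq duhamel}. Hence the limits are continuous. They are isometric
because $\Theta_t$ is.

It remains to prove that the range of $\cW^-$ is dense. Let $\Psi(t)$ be a
solution of norm $1$ in $\cS\cap\cH$, and write $\langle\,\cdot\,\rangle$
for expectation values in it. For $t\le-1$, put
\[
V=\frac12\Bigl\langle\sum_j(x_jp_j+p_jx_j)\Bigr\rangle,\quad
I_0=\frac{1}{2\omega}\Bigl\langle\sum_j(p_j^2+\omega^2x_j^2)\Bigr\rangle,\quad
I_1=\frac{\langle\widehat H\rangle}{\omega}-\frac{V}{4\omega^3}.
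\]
Then $|V|\le I_0$, and $I_1+c\ge\frac34I_0+1$ for a constant $c$. From
\eqref{eq heis},
\[
\frac{dI_1}{dt}
=\frac{3}{4\omega^3}\Bigl\langle\sum_j(x_j^4-\beta x_j)\Bigr\rangle
-\frac{3V}{8\omega^5}\ \ge\ -c'|t|^{-3/2}(I_1+c).
\]
By Gronwall's inequality, $I_1$ and $I_0$ are bounded as $t\to-\infty$. Up
to an additive constant, $I_0/\hbar$ is the expectation of $\sN$ in the
state $\Theta_t^{-1}\Psi(t)$. Therefore the projection of $\Psi(0)$ on
$\bigoplus_{d'\le d}\cW^-\cF_{N,d'}$ has squared norm
\[
\lim_{t\to-\infty}\sum_{|\la|\le d}
|\langle\Phi^-_\la(t),\Psi(t)\rangle|^2\ \ge\ 1-\frac{c''}{d}.
\]
Letting $d\to\infty$ proves the claim.
\end{proof}

Next we turn to the polynomials. Let $P_\la=P_\la(\,\cdot\,;q,\tau)$ be the
monic Macdonald polynomials in $N$ variables \cite{Mac}. Put
$\xi^0=\xi(0)=(\tau^{N-1},\dots,\tau,1)$ and
\[
d_\la=\frac{\tau^{\sum_j(j-1)\la_j}}
{P_\la(\xi^0)\prod_{(j,l)\in\la}(1-q^{\la_j-l+1}\tau^{\la'_l-j})}.
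\]

\begin{dfn}\label{def ASC}
The polynomials $U_\la=U^{(a)}_\la(y;q,\tau)$ are defined by
\begin{equation}\label{eq gen}
\prod_{j=1}^N(x_j,ax_j;q)_\infty\sum_\la d_\la P_\la(x)P_\la(y)
=\sum_\la d_\la P_\la(x)U_\la(y).
\end{equation}
For $\mu\in\Lambda_n\times\Lambda_{N-n}$, list the entries of $y(\mu)$ as
$z_1>\dots>z_n>0$ and $z_{n+1}<\dots<z_N<0$. We set
\[
w(\mu)=c_n\prod_{j=1}^N|z_j|\,(qz_j,qz_j/a;q)_\infty\prod_{j<l}\delta(z_j,z_l),
\]
where
\[
\delta(u,v)=|u-v|\,|u|^{2k-1}\frac{(qv/(\tau u);q)_\infty}{(\tau v/u;q)_\infty},
\qquad
\frac{c_n}{c_{n-1}}=\prod_{j=0}^{N-n-1}
\frac{\delta(a\tau^j,\tau^{n-1})}{\delta(\tau^{n-1},a\tau^j)},
\]
and $c_0>0$ is fixed by $\sum_\mu w(\mu)=1$.
\end{dfn}

Write $\la^{(j)}$ for $\la$ with a box added in row $j$. With
$\xi=\xi(\la)$, put
\[
m_j(\la)=\prod_{l\ne j}\frac{\tau\xi_j-\xi_l}{\xi_j-\xi_l},\qquad
\tilde m_j(\la)=\prod_{l\ne j}\frac{\xi_j-\tau\xi_l}{\xi_j-\xi_l}.
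\]
We use the following known results. The orthogonality is Stokman's theorem
for the big $q$-Jacobi polynomials with parameters $(0,0,1,-a)$ \cite{St1},
\cite{St2}; see \cite[Section 5]{BF}. The formulas restate the Pieri
formula, the norms and the special values in \cite[Section 4]{BF}.

\begin{prop}[Baker--Forrester, Stokman]\label{prop ASC}
The $U_\la$ form a basis of the symmetric polynomials, orthogonal with
respect to $w$, and
\begin{equation}\label{eq norm}
\|U_\la\|^2=\frac{\tau^{(N-1)|\la|}\,U_\la(\xi^0)}{d_\la P_\la(\xi^0)},\qquad
\sum_\la d_\la P_\la(x)U_\la(\xi^0)=\prod_{j=1}^N(ax_j;q)_\infty .
\end{equation}
In the basis $\widehat U_\la=U_\la/\|U_\la\|$, all entries of the symmetric
matrix $\sJ$ vanish except
\begin{equation}\label{eq pieri}
\begin{split}
\sJ_{\la\la}&=(1+a)\,e_1(\xi),\\
\sJ_{\la^{(j)}\la}=\sJ_{\la\la^{(j)}}
&=\bigl(-a\,\tau^{1-N}\xi_j(1-q\xi_j)\,m_j(\la)\,
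\tilde m_j(\la^{(j)})\bigr)^{1/2},
\end{split}
\end{equation}
where $\xi=\xi(\la)$.
\end{prop}

\medskip

{\bf A proof of Theorem \ref{thm main}.}
The points $y(\mu)$ form a bounded set and are distinct modulo
$\mathfrak S_N$. By the Stone--Weierstrass theorem, the symmetric
polynomials are dense in $\ell^2(\mathrm M,w)$. Hence the vectors
\[
v_\mu=\bigl(\sqrt{w(\mu)}\,\widehat U_\la(y(\mu))\bigr)_{\la\in\Lambda_N}
\]
form an orthonormal basis of $\ell^2(\Lambda_N)$, and
$\sJ v_\mu=e_1(y(\mu))v_\mu$.

Fix $k$. Call $(\hbar,\beta)$ generic if $\beta\ne0$ and the numbers
\[
e_1(y(\mu))=\sum_je^{-2\pi\hbar\ell_j(\mu^+)}
-e^{-2\pi\beta}\sum_je^{-2\pi\hbar\ell_j(\mu^-)}\qquad(\mu\in\mathrm M)
\]
are distinct. These are countably many distinct real analytic functions of
$(\hbar,\beta)$, so the generic parameters are dense.

We first show that $K^\pm$ are diagonal in the basis $h_\mu$. By Theorem
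\ref{thm integral}, the matrix of $J(t)$ between the states of $\cF_{n,d}$
tends to a diagonal matrix $\Delta^\pm$ as $t\to\pm\infty$. The entries of
$\Delta^+$ are $e_1(y(\mu))$, and those of $\Delta^-$ are
$(1+a)e_1(\xi(\la))$. Since $J(t)\cU(t,0)=\cU(t,0)J(0)$, we have
\[
\langle\cW^\pm f',J(0)\cW^\pm f\rangle
=\lim_{t\to\pm\infty}
\langle f',|t|^{\ii K^\pm}\Delta^\pm|t|^{-\ii K^\pm}f\rangle
\qquad(f,f'\in\cF_{n,d}).
\]
A trigonometric polynomial in $\log|t|$ which has a limit is constant. Hence
$K^\pm$ commutes with $\Delta^\pm$. For generic parameters $\Delta^\pm$ has
simple spectrum, so $K^\pm$ is diagonal. By continuity it is always diagonal.

It follows that $\Psi^-_\la(t)=\cU(t,0)\cW^-h_\la$ and
$\Psi^+_\mu(t)=\cU(t,0)\cW^+h_\mu$ have the asymptotics stated in (1). Two
solutions with the same asymptotics are unit vectors whose inner product has
modulus $1$, which gives the uniqueness. By Proposition \ref{prop wave},
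both families are orthonormal and the $\Psi^-_\la$ are complete.

By Theorem \ref{thm integral} (1), every finite principal submatrix of
$(\langle\Psi^-_\nu,J\Psi^-_\la\rangle)$ is conjugate to that of $\sJ$ by a
diagonal unitary matrix. By compactness of $U(1)^{\Lambda_N}$, we can choose
the phases of the $\Psi^-_\la$ so that the whole matrix is $\sJ$. By Theorem
\ref{thm integral} (2), we have $J\Psi^+_\mu=e_1(y(\mu))\Psi^+_\mu$. For
generic parameters the eigenvalues of $\sJ$ are simple. So the coordinate
vector of $\Psi^+_\mu$ is $v_\mu$ up to a phase, which is \eqref{eq main}.

Arbitrary parameters are limits of generic ones. Both
$\langle\cW^+h_\mu,\cW^-h_\la\rangle$ and the right hand side of
\eqref{eq main} are continuous in $(\hbar,\beta)$, and the countably many
phases converge along a subsequence. Hence \eqref{eq main} holds in general.
Since the $v_\mu$ are complete, so are the $\Psi^+_\mu$. \qed

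\medskip

{\bf A proof of Corollary \ref{cor}.}
Part (1) is \eqref{eq main} with the weight and the norms of \cite{AC}. The
probability in (2) is $w(\mu)$ for the $\mu$ with $y(\mu)=\xi^0$. Since
$\|v_\mu\|=1$, the formulas \eqref{eq norm} give
\[
\frac1{w(\mu)}=\sum_\la\frac{U_\la(\xi^0)^2}{\|U_\la\|^2}
=\sum_\la d_\la P_\la(\tau^{1-N}\xi^0)U_\la(\xi^0)
=\prod_{j=0}^{N-1}(a\tau^{-j};q)_\infty .
\]
This proves (2). \qed

\section{Reduction to equations of KZ type}

In this section, we prove Theorem \ref{thm integral}. We first construct
$J(t)$ and prepare three lemmas. Then we treat the two limits separately.

\begin{dfn}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $z>0$ we define
symmetric operators on $\cK\otimes\C^2$ by
\[
A=\Bigl(\frac{z^2+t}{2}-x_1^2\Bigr)\sigma_3
+\Bigl(zx_1-\frac\beta z\Bigr)\sigma_1-p_1\sigma_2,\qquad
B=\frac z2\sigma_3+x_1\sigma_1 .
\]
\end{dfn}

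We have
\[
\ii[B,A]=-zp_1\sigma_1+(tx_1-2x_1^3+\beta)\sigma_2+(x_1p_1+p_1x_1)\sigma_3 .
\]
Together with \eqref{eq heis}, this gives
\begin{equation}\label{eq flat}
\partial_tA-\partial_zB+\ii[\widehat H/\hbar+B,A]=0 .
\end{equation}
Let $\cV_t(z',z)$ be the propagator of $\ii\partial_z\psi=A\psi$, and let
$\cU_z(t,t')$ be that of $\ii\partial_t\psi=(\widehat H/\hbar+B)\psi$. They
exist by Lemma \ref{lem prop}. For $\psi\in\cS\otimes\C^2$, the function
$(\ii\partial_{z'}-A)\,\cU_{z'}(t,0)\cV_0(z',z)\psi$ vanishes at $t=0$, and
it solves the $t$-equation by \eqref{eq flat}. Hence it is zero, that is,
\begin{equation}\label{eq square}
\cV_t(z',z)\,\cU_z(t,0)=\cU_{z'}(t,0)\,\cV_0(z',z).
\end{equation}

Put $\Pi=(1+\sigma_1)/2$, and define $\iota:\cH\to\cK\otimes\C^2$ by
$\iota\psi=(\psi,0)$. For $R>1$, the operators
\[
Y_R(t)=\iota^*\,\cV_t(R,1/R)\,\Pi\,\cV_t(1/R,R)\,\iota
\]
satisfy $0\le Y_R(t)\le1$. Choose a sequence $R\to\infty$ along which
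$Y_R(0)$ converges weakly to an operator $Y(0)$.

\begin{prop}
Along this sequence, $Y_R(t)$ converges weakly to
$Y(t)=\cU(t,0)Y(0)\cU(0,t)$ for every $t$.
\end{prop}

\begin{proof}
Let $\psi\in\cS\cap\cH$. The function
$e^{-\ii Rt/2}(1+x_1\sigma_1/R)\,\iota\,\cU(t,0)\psi$ solves the
$t$-equation at $z=R$ up to an error of order $1/R$. Hence
\[
\cU_R(t,0)\iota\psi-e^{-\ii Rt/2}\iota\,\cU(t,0)\psi\to0 .
\]
On the other hand, $\|\cU_{1/R}(t,0)-\cU_0(t,0)\|\le|t|/(2R)$, and
$\cU_0(t,0)$ commutes with $\Pi$. So \eqref{eq square} shows that
$\cU(0,t)Y_R(t)\cU(t,0)-Y_R(0)\to0$ weakly.
\end{proof}

We define the first integral by
\begin{equation}\label{eq J}
J(t)=\frac{[N]}{q\tau^{N-1}}\bigl((1-a)Y(t)+a\bigr),\qquad
[N]=\frac{1-\tau^N}{1-\tau}.
\end{equation}

The operator $A$ commutes with the permutations fixing the index $1$. Let
$\cF'\subset\cF$ be the subspace of vectors invariant under them, and let
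$\sP$ be the symmetrizer of $\mathfrak S_N$. Put $b=b_1$ and
\[
C=[b,b^*]=1+k\sum_{l>1,\ \ve_l=\ve_1}s_{1l},\qquad
T=\sum_{\ve_l\ne\ve_1}s_{1l}.
\]
Then $\ve_1$ commutes with $C$ and anticommutes with $T$. On $\cF'$ we have
$1+\sum_{l>1}s_{1l}=N\sP$, so
\begin{equation}\label{eq CT}
C+kT=1-k+kN\sP,\qquad C-kT=1-k+kN\ve_1\sP\ve_1 .
\end{equation}
For $\la\in\Lambda_n$, divide $\{1,\dots,n\}$ into the maximal intervals on
which $\la_j$ is constant. Let $I(\la)$ be the set of their first elements
and $\tilde I(\la)$ the set of their last elements. Since
$\ell_{j+1}=\ell_j-k$ within an interval, any function $F$ satisfies
\begin{equation}\label{eq tel}
\sum_{j\in I(\la)}F(\ell_j)-\sum_{j\in\tilde I(\la)}F(\ell_j-k)
=\sum_{j=1}^n\bigl(F(\ell_j)-F(\ell_j-k)\bigr).
\end{equation}
We also use the multiplicative form of this identity.

\begin{lem}\label{lem block}
{\rm(1)} The space $\cF'$ is an orthogonal direct sum of finite-dimensional
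subspaces $\cE_\mu\ni h_\mu$ $(\mu\in\mathrm M)$, which are stable under
$\ve_1$, $bb^*$, $b^*b$ and $T$. On $\cE_\mu$, the operator $\sP$ is the
projection onto $h_\mu$. On the part of $\cE_\mu$ where $\ve_1=\pm1$, the
eigenvalues of $bb^*$ are $\ell_j(\mu^\pm)+1$ $(j\in I(\mu^\pm))$ and those
of $b^*b$ are $\ell_j(\mu^\pm)$ $(j\in\tilde I(\mu^\pm))$. They are simple.

{\rm(2)} For $\la\in\Lambda_N$, the unit eigenvectors $f_{\la,j}$ of $bb^*$
and $\tilde f_{\la,j}$ of $b^*b$ in $\cE_\la$ can be chosen so that
\begin{equation}\label{eq overlap}
\langle f_{\la,j},h_\la\rangle
=\Bigl(\frac1N\prod_{l\ne j}\frac{\ell_j-\ell_l+k}{\ell_j-\ell_l}\Bigr)^{1/2},
\quad
\langle\tilde f_{\la,j},h_\la\rangle
=\Bigl(\frac1N\prod_{l\ne j}\frac{\ell_l-\ell_j+k}{\ell_l-\ell_j}\Bigr)^{1/2}.
\end{equation}
With this choice, $b^*f_{\la,j}=\sqrt{\ell_j(\la)+1}\,\tilde f_{\la^{(j)},j}$.
\end{lem}

\begin{proof}
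Take first $\ve=(1,\dots,1)$. The map $P\mapsto P(b_1^*,\dots,b_N^*)
e^{-|\eta|^2/2}$ identifies multiplication by the variables with the $b_j^*$
and the Dunkl operators with the $b_j$. We use the following properties of
the nonsymmetric Jack polynomials $\zeta_\alpha$ \cite{BDF}, \cite{DX},
\cite{KS}. They form an orthogonal basis. The span $M_\la$ of the
$\zeta_\alpha$ with $\alpha\in\mathfrak S_N\la$ is $\mathfrak S_N$-stable and
contains $h_\la$. For $j\in I(\la)$, those with $\alpha_1=\la_j$ span the
eigenspace of $b_1b_1^*$ in $M_\la$ with eigenvalue $\ell_j+1$. This
eigenspace contains exactly one line of vectors symmetric in the other
variables, and $b_1^*$ maps it into $M_{\la^{(j)}}$ by the Knop--Sahi
recursion. For $j\in\tilde I(\la)$, those with $\alpha_N=\la_j$ span the
eigenspace of $b_N^*b_N$ with eigenvalue $\ell_j$, which again contains
exactly one line of vectors symmetric in the other variables.

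Set $\cE_\la=M_\la\cap\cF'$. For general $\mu$, set
\[
\cE_\mu=(\cE_{\mu^+}\otimes h_{\mu^-})\oplus(h_{\mu^+}\otimes\cE_{\mu^-}).
\]
The summands correspond to $\ve_1=1$ and $\ve_1=-1$, and a summand is
omitted if its well is empty. The statement about $\sP$ holds because the
$h_\mu$ span the symmetric vectors. Stability under $T$ then follows from
\eqref{eq CT}. This proves (1).

On $\cE_\la$ we have $bb^*-kN\sP=b^*b+1-k$. Taking the ratio of
characteristic polynomials and using \eqref{eq tel}, we get
\[
1+kN\sum_{j\in I(\la)}\frac{|\langle f_{\la,j},h_\la\rangle|^2}{z-\ell_j}
=\prod_{l=1}^N\frac{z-\ell_l+k}{z-\ell_l}.
\]
The residues give the first formula in \eqref{eq overlap}, and the
reciprocal ratio gives the second. All these overlaps are positive. The
vector $b^*f_{\la,j}\in\cE_{\la^{(j)}}$ has norm $\sqrt{\ell_j+1}$ and is an
eigenvector of $b^*b$ with eigenvalue $\ell_j+1$. It is a positive multiple
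of $\tilde f_{\la^{(j)},j}$, because
$N\langle h_{\la^{(j)}},b^*h_\la\rangle
=\langle h_{\la^{(j)}},\sum_lb_l^*h_\la\rangle>0$
by the Pieri rule for Jack polynomials \cite{Mac}.
\end{proof}

In the next lemma, the words diagonal and off-diagonal refer to the factor
$\C^2$.

\begin{lem}\label{lem av}
Let $\cA(s)=D\sigma_3+X+Z$, where $D$ is a nonvanishing scalar function, $X$
is off-diagonal and $Z$ is diagonal. Let $E$ be diagonal, and put
$G=X\sigma_3/(2D)+ZX/(4D^2)$. Then
\[
(\ii\partial_s-\cA)(1+G)=(1+G)(\ii\partial_s-D\sigma_3-E)+\cR,
\]
where
\begin{equation}\label{eq R}
\cR=\ii\frac{dG}{ds}+GE-\frac{(X+Z)ZX}{4D^2}
+\Bigl(E-Z-\frac{X^2\sigma_3}{2D}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Since $G$ is off-diagonal,
$[G,D\sigma_3]=2DG\sigma_3=X+ZX\sigma_3/(2D)$. Expand both sides.
\end{proof}

In both limits the main part of $X$ is $\Omega W(c)$ for a scalar $c$, where
\[
W(c)=\sqrt\hbar\,(c\,\eta_1\sigma_1+\ii\nabla_1\sigma_2).
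\]
This operator satisfies
\begin{equation}\label{eq W}
W(1)=\sqrt{2\hbar}\begin{pmatrix}0&b\\ b^*&0\end{pmatrix},\qquad
W(c)^2=\hbar\bigl((c^2-1)\eta_1^2+bb^*+b^*b+cC\sigma_3\bigr).
\end{equation}
Near the points where $G$ is not small, we need three classical systems for
a $\C^2$-valued function $\psi(r)$. The first is the Landau--Zener problem.

\begin{lem}\label{lem two}
Let $g>0$ and $\kappa\in\R$.

{\rm(1)} For $\ii\psi'=(r\sigma_3+g\sigma_1)\psi$, the upper left entry of
the propagator from $r=L$ to $r=-L$ tends to $e^{-\pi g^2/2}$ as
$L\to\infty$.

{\rm(2)} For $\ii\psi'=-(\frac12\sigma_3+\frac\beta r\sigma_1)\psi$, a unit
solution with $(1-\Pi)\psi\to0$ as $r\to+0$ satisfies
$|\psi_1|^2\to1/(1-a)$ as $r\to\infty$.

{\rm(3)} For $\ii\psi'=((\frac r2-\frac\kappa r)\sigma_3+g\sigma_1)\psi$, a
unit solution with $\psi_2\to0$ as $r\to+0$ satisfies
\[
|\psi_1|^2\to\frac{1+e^{2\pi\kappa-\pi g^2}}{1+e^{2\pi\kappa}}
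\qquad(r\to\infty).
\]
\end{lem}

\begin{proof}
(1) A solution with $\psi_2\to0$ as $r\to+\infty$ is given by the parabolic
cylinder function $\psi_1=D_\nu(z)$, where $\nu=-\ii g^2/2$ and
$z=\sqrt2e^{\ii\pi/4}r$. On both rays $\arg z=\pi/4$ and $\arg z=-3\pi/4$ we
have $D_\nu(z)=z^\nu e^{-z^2/4}+O(|z|^{-1})$. So the entry tends to
$e^{-\ii\pi\nu}$.

(2) In terms of Bessel functions, $(\psi_1+\psi_2,\psi_1-\psi_2)$ is
proportional to
$\sqrt r\,(J_{\ii\beta-1/2}(r/2),\ \ii J_{\ii\beta+1/2}(r/2))$. This is
asymptotic to a multiple of $(\cos\theta,\ii\sin\theta)$ with
$\theta=(r-\ii\pi\beta)/2$. Hence $|\psi_2/\psi_1|^2\to e^{-2\pi\beta}$.

(3) Up to a phase,
$\psi_1=r^{\ii\kappa}e^{-\ii r^2/4}\,
{}_1F_1(\ii g^2/2;\,1/2+\ii\kappa;\,\ii r^2/2)$.
By the asymptotics of the Kummer function, $|\psi_1|^2$ tends to
$e^{-\pi g^2/2}\cosh\pi(\kappa-g^2/2)/\cosh\pi\kappa$.
\end{proof}

From now on we put $z=\omega s$ and transport the equation
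$\ii\partial_s\psi=\omega A\psi$ to the variables $(\ve,\eta)$ by
$\Theta_t$. The widths of the transition layers contain a large constant
$L$. We write $\approx$ if the norm of the difference tends to $0$ under
$\lim_{L\to\infty}\limsup_{\Omega\to\infty}\limsup_{R\to\infty}$. As the
propagator is unitary, errors made on successive intervals simply add up.

\subsection{The case of $t\to-\infty$}

The operator $\omega A$ has the form in Lemma \ref{lem av}, with
\[
D=\frac{\Omega^2(s^2-1)}{2},\qquad
X=\Omega W(s)-\frac\beta s\sigma_1,\qquad Z=-\hbar\eta_1^2\sigma_3 .
\]
We take $E=Z+\Omega^2W(s)^2\sigma_3/(2D)$. By \eqref{eq W}, this is
$\operatorname{diag}(E_0(s),-E_0(-s))$, where $E_0$ is the Hamiltonian of
the equation of KZ type
\begin{equation}\label{eq kz}
\ii\frac{d\psi}{ds}=E_0(s)\psi,\qquad
E_0(s)=\hbar\Bigl(\frac{bb^*}{s-1}-\frac{b^*b}{s+1}\Bigr).
\end{equation}
It preserves each $\cE_\la$ and is Hermitian for real $s$. On the set where
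$s\ge L/\Omega^2$ and $|s-1|\ge L/\Omega$, the formulas of Lemma
\ref{lem av} give
\[
G=O\Bigl(\frac{1}{\Omega|s-1|}+\frac{1}{\Omega^2s}\Bigr),\qquad
\cR=O\Bigl(\frac{1}{\Omega(s-1)^2}+\frac{1}{\Omega s(s+1)}
+\frac{1}{\Omega^2s^2}\Bigr).
\]
So $G=O(1/L)$ there, and the integral of $\cR$ is
$O(1/L+\Omega^{-1}\log\Omega)$. By \eqref{eq duhamel}, on each of the two
components of this set the true evolution is $\approx$ the evolution with
the Hamiltonian $D\sigma_3+E$.

Put $c=1+k(N-1)$, so that $Ch_\la=ch_\la$. Let $\psi_\la(s)\in\cE_\la$ be
the solution of \eqref{eq kz} in the lower half plane with
$\psi_\la\sim(s/2)^{-\ii\hbar c}h_\la$ at infinity, where
$-\pi\le\arg s\le0$. Define $u_\la,\tilde u_\la\in\cE_\la$ by
\begin{align*}
\psi_\la&\sim\Bigl(\frac{s-1}{2}\Bigr)^{-\ii\hbar bb^*}u_\la
&&(s\to1+0),\\
\psi_\la&\sim q^{c/2}\Bigl(\frac{-1-s}{2}\Bigr)^{\ii\hbar b^*b}\tilde u_\la
&&(s\to-1-0).
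\end{align*}
Continuing below the singular points, we find that on the interval $(-1,1)$
\begin{equation}\label{eq inside}
\begin{aligned}
\psi_\la&\sim\Bigl(\frac{1-s}{2}\Bigr)^{-\ii\hbar bb^*}q^{bb^*/2}u_\la
&&(s\to1-0),\\
\psi_\la&\sim q^{c/2}\Bigl(\frac{1+s}{2}\Bigr)^{\ii\hbar b^*b}
q^{b^*b/2}\tilde u_\la&&(s\to-1+0).
\end{aligned}
\end{equation}
Write $u_{\la,j}=\langle f_{\la,j},u_\la\rangle$ and
$\tilde u_{\la,j}=\langle\tilde f_{\la,j},\tilde u_\la\rangle$.

\medskip

{\bf A proof of Theorem \ref{thm integral} (1).}
We follow the solution which equals $(h_\la,0)$ at $z=R$ as $s$ decreases.
We omit overall phases which do not depend on $\la$. At $s=1+L/\Omega$ the
solution is $\approx(\psi_\la(s),0)$.

For $r=\Omega(s-1)\in[-L,L]$, the Hamiltonian with respect to $r$ is
$r\sigma_3+W(1)+O(\Omega^{-1})$. By Lemma \ref{lem block} (2), its main part
preserves the plane spanned by $(f_{\la,j},0)$ and
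$(0,\tilde f_{\la^{(j)},j})$. On this plane it is the system in Lemma
\ref{lem two} (1) with $g^2=2\hbar(\ell_j+1)$, so that
$e^{-\pi g^2}=q\xi_j$. Thus the first component is multiplied by
$q^{bb^*/2}$, in agreement with \eqref{eq inside}. The modulus of the second
component is determined by unitarity.

Let $\varphi_{\nu,j}$ be the solution of \eqref{eq kz} on $(-1,1)$ which is
asymptotic to $((1+s)/2)^{\ii\hbar b^*b}\tilde f_{\nu,j}$ as $s\to-1$. Then
$\varphi_{\nu,j}(-s)$ solves the equation with the Hamiltonian $-E_0(-s)$.
Hence at $s=L/\Omega^2$ our solution is $\approx$
\begin{equation}\label{eq at zero}
\Bigl(\psi_\la(0),\ \sum_{j\in I(\la)}e^{\ii\theta(\ell_j)}
\sqrt{1-q\xi_j}\;u_{\la,j}\,\varphi_{\la^{(j)},j}(0)\Bigr).
\end{equation}
The phase $\theta(\ell_j)$ depends on $L$ and $\Omega$, but it depends on
$(\la,j)$ only through $\ell_j(\la)$.

For $r=\Omega^2s\in(0,L]$, the Hamiltonian with respect to $r$ is that of
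Lemma \ref{lem two} (2), up to an error $O(\Omega^{-1})$ which is uniform in
$r$. That system transports $\Pi$ from $r=0$ to a numerical projection of
rank one at $r=L$, whose upper left entry is $\approx1/(1-a)$. So it
transports $(1-a)\Pi+a$ to a matrix which is $\approx$
\[
\begin{pmatrix}1+a&\sqrt{-a}\,e^{\ii\theta_0}\\
\sqrt{-a}\,e^{-\ii\theta_0}&0\end{pmatrix}
\]
for a real $\theta_0$ independent of $\la$. The matrix elements of
$(1-a)Y_R(t)+a$ are $\approx$ those of this matrix between the vectors
\eqref{eq at zero}. Since the $\cE_\la$ are orthogonal, only the entries
$(\la,\la)$, $(\la^{(j)},\la)$ and $(\la,\la^{(j)})$ remain.

Inner products of solutions of \eqref{eq kz} are constant on $(-1,1)$, so we
can compute them from \eqref{eq inside}. We use Lemma \ref{lem conn} below
and the partial fraction identity
$\sum_j\xi_jm_j(\la)=\tau^{N-1}e_1(\xi)$. The diagonal entry is
\[
(1+a)\sum_{j\in I(\la)}q\xi_j|u_{\la,j}|^2
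=\frac{q\tau^{N-1}}{[N]}\,(1+a)\,e_1(\xi).
\]
The entry $(\la^{(j)},\la)$ is
\[
e^{\ii\theta_0+\ii\theta(\ell_j)}
\bigl(-a\,(1-q\xi_j)\,q^c\,q\xi_j\bigr)^{1/2}\,
\overline{\tilde u_{\la^{(j)},j}}\;u_{\la,j}.
\]
Since $q^c=q\tau^{N-1}$, its modulus is
$q\tau^{N-1}[N]^{-1}\sJ_{\la^{(j)}\la}$, by \eqref{eq pieri} and Lemma
\ref{lem conn}. Its argument is $\vartheta_{\la^{(j)}}-\vartheta_\la$, where
\[
\vartheta_\la=\vartheta^0_\la+|\la|\theta_0
+\sum_{j=1}^N\sum_{m=0}^{\la_j-1}\theta(m+k(N-j))
\]
and $\vartheta^0_\la$ is given by the same lemma.

The matrices $(e^{\ii(\vartheta_\nu-\vartheta_\la)}\sJ_{\nu\la})_{|\la|,|\nu|\le d}$
with arbitrary real $\vartheta$ form a compact set. Let $R\to\infty$, then
$t\to-\infty$, and then $L\to\infty$. In view of \eqref{eq J}, the distance
from the matrix of $J(t)$ to this set tends to $0$. \qed

\begin{lem}\label{lem conn}
We have $|u_{\la,j}|^2=m_j(\la)/[N]$ and
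$|\tilde u_{\la,j}|^2=\tilde m_j(\la)/[N]$. There are real numbers
$\vartheta^0_\la$ such that $\overline{\tilde u_{\la^{(j)},j}}\,u_{\la,j}$
has the argument $\vartheta^0_{\la^{(j)}}-\vartheta^0_\la$.
\end{lem}

\begin{proof}
We first recall the classical connection formula for the generalized
hypergeometric system, with a proof. Let $\sA$ be a Hermitian matrix with
simple eigenvalues $\alpha_j$, let $v$ be a unit vector, and let
$\gamma\in\R$. Denote by $\alpha'_j$ the eigenvalues of
$\sA'=\sA-\gamma vv^*$. Suppose that on $(0,1)$
\begin{equation}\label{eq okubo}
\ii\frac{d\psi}{d\zeta}
=\Bigl(\frac{\sA}{\zeta}+\frac{\gamma vv^*}{1-\zeta}\Bigr)\psi,
\end{equation}
with $\psi\sim(1-\zeta)^{\ii\gamma}v$ as $\zeta\to1$ and
$\psi\sim\zeta^{-\ii\sA}u$ as $\zeta\to0$. Then, in an eigenbasis of $\sA$,
\begin{equation}\label{eq thomae}
u_j=v_j\,\Gamma(1+\ii\gamma)\prod_l
\frac{\Gamma(1+\ii\alpha_j-\ii\alpha_l)}{\Gamma(1+\ii\alpha_j-\ii\alpha'_l)}.
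\end{equation}
Indeed, put $F(z)=(z-\ii\sA)\int_0^1\zeta^{z-1}\psi\,d\zeta$ for
$\operatorname{Re}z>0$. From
$\ii\zeta(1-\zeta)\,d\psi/d\zeta=(\sA-\zeta\sA')\psi$ we get
\[
F(z)=\bigl(1+\ii\gamma vv^*(z+1-\ii\sA)^{-1}\bigr)F(z+1).
\]
Moreover, $F(z+n)=\Gamma(1+\ii\gamma)n^{-\ii\gamma}v+o(1)$ as $n\to\infty$.
The component of $F$ orthogonal to $v$ is periodic, hence zero. For the
component along $v$, the factor in the recursion is
$\det(z+1-\ii\sA')/\det(z+1-\ii\sA)$. Therefore
\[
F(z)=\Gamma(1+\ii\gamma)\prod_l
\frac{\Gamma(z+1-\ii\alpha_l)}{\Gamma(z+1-\ii\alpha'_l)}\;v .
\]
Since $u_j=\lim_{z\to\ii\alpha_j}F_j(z)$, we obtain \eqref{eq thomae}.

Now put $\zeta=(s-1)/(s+1)$ in \eqref{eq kz}, and remove the scalar factor
$(1-\zeta)^{\ii\hbar(1-k)}$. We obtain \eqref{eq okubo} with
$\sA=\hbar bb^*$, $v=h_\la$, $\gamma=\hbar kN$ and
$\sA'=\hbar(b^*b+1-k)$. The function $\psi_\la(-s)$ leads in the same way to
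$\sA=-\hbar b^*b$ and $\sA'=-\hbar(bb^*-1+k)$. Put
\[
g(x)=\frac{\Gamma(1+\ii\hbar x)}{\Gamma(1+\ii\hbar(x+k))},\qquad
g_0=\frac{\Gamma(1+\ii\hbar kN)}{\Gamma(1+\ii\hbar k)}.
\]
By \eqref{eq thomae}, Lemma \ref{lem block} and \eqref{eq tel},
\[
u_{\la,j}=g_0\langle f_{\la,j},h_\la\rangle\prod_{l\ne j}g(\ell_j-\ell_l),
\qquad
\tilde u_{\la,j}=g_0\langle\tilde f_{\la,j},h_\la\rangle
\prod_{l\ne j}g(\ell_l-\ell_j).
\]
From $|\Gamma(1+\ii x)|^2=\pi x/\sinh\pi x$ we get
\[
|g(x)|^2=\tau^{-1/2}\frac{x}{x+k}\,\frac{1-\tau q^x}{1-q^x},\qquad
|g_0|^2=\frac{N\tau^{(N-1)/2}}{[N]}.
\]
Together with \eqref{eq overlap}, this gives the moduli.

The argument of $\overline{\tilde u_{\la^{(j)},j}}\,u_{\la,j}$ is
$\sum_{l\ne j}\phi(\ell_j-\ell_l)$, where $\phi(x)=\arg g(x)-\arg g(-x-1)$.
Choose a real function $\widetilde\phi$ with
$\widetilde\phi(x+1)-\widetilde\phi(x)=\phi(x)$. Since
$\phi(x-1)=-\phi(-x)$, we also have
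$\widetilde\phi(x-1)-\widetilde\phi(x)=\phi(-x)$. Hence
$\vartheta^0_\la=\sum_{j<l}\widetilde\phi(\ell_j-\ell_l)$ has the required
property.
\end{proof}

\subsection{The case of $t\to+\infty$}

In the variables $(\ve,\eta)$ we have exactly
\[
\omega p_1=\ve_1\bigl(-\ii\Omega\sqrt\hbar\,\nabla_1+\ii\hbar kT_\Omega\bigr),
\qquad
T_\Omega=\sum_{\ve_l\ne\ve_1}
\frac{1}{1+\sqrt\hbar(\eta_1+\eta_l)/\Omega}\,s_{1l}.
\]
The coefficients of $T_\Omega$ and their derivatives are bounded on the
support of $\chi$, uniformly for large $\Omega$. Also,
\begin{equation}\label{eq TT}
T-T_\Omega=\frac{\sqrt\hbar}{\Omega}(\eta_1T_\Omega+T_\Omega\eta_1).
\end{equation}
Conjugation by $\Sigma=\operatorname{diag}(1,\ve_1)$ turns $\omega A$ into
\[
\frac{\Omega^2s}{2}(\sigma_1+s\sigma_3)
+\Omega\sqrt\hbar\bigl(\eta_1(s\sigma_1-\sigma_3)+\ii\nabla_1\sigma_2\bigr)
-\hbar\eta_1^2\sigma_3
+\Bigl(\hbar kT_\Omega-\frac{\beta\ve_1}{s}\Bigr)\sigma_1 .
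\]
We diagonalize the first term by the rotation
$Q(s)=\exp(-\frac{\ii}{2}\sigma_2\operatorname{arccot}s)$. Put
$\rho=\sqrt{1+s^2}$. The equation for $Q^{-1}\Sigma\psi$ has the form in
Lemma \ref{lem av}, with
\begin{align*}
D&=\frac{\Omega^2s\rho}{2},&
Z&=\frac1\rho\Bigl(\hbar kT_\Omega-\frac{\beta\ve_1}{s}
-\hbar s\eta_1^2\Bigr)\sigma_3,\\
X&=\Omega W(\rho)+X_0,&
X_0&=\frac1\rho\bigl(\hbar ksT_\Omega-\beta\ve_1+\hbar\eta_1^2\bigr)\sigma_1
+\frac{\sigma_2}{2\rho^2}.
\end{align*}
As $s\to\infty$, this change of frame leaves the first component unchanged.
As $s\to0$, it turns $\Pi$ into $(1+\ve_1\sigma_3)/2$. We take
\begin{equation}\label{eq E out}
E=\frac{\hbar(bb^*+b^*b)-\beta\ve_1}{s\rho}\,\sigma_3
+\frac{\hbar C}{s}+\frac{\hbar kT}{\rho}\,\sigma_3 .
\end{equation}
This operator is Hermitian and preserves each $\cE_\mu\otimes\C^2$.

Let us estimate \eqref{eq R} for $s\ge L/\Omega$. We have
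$X=O(\Omega\rho)$, $Z=O(\rho/s)$, $E=O(1/s)$ and $G=O(1/(\Omega s))$. The
first three terms of $\cR$ are $O(1/(\Omega s^2))$. By \eqref{eq W}, the
last term equals
\[
\Bigl(\frac{\hbar k(T-T_\Omega)}{\rho}
-\frac{W(\rho)X_0+X_0W(\rho)}{\Omega s\rho}
-\frac{X_0^2}{\Omega^2s\rho}\Bigr)\sigma_3 .
\]
Here $X_0=O(1)$ and
\[
W(\rho)X_0+X_0W(\rho)=\hbar^{3/2}ks\,(\eta_1T_\Omega+T_\Omega\eta_1)+O(1).
\]
By \eqref{eq TT}, the two contributions which are not integrable at
$s=\infty$ cancel. Hence $\cR=O(1/(\Omega s^2))$. The cut-off $\chi$
commutes with $C$, $T$ and $\ve_1$, so the error caused by $[E,\chi]$ obeys
the same bound. Thus $G$ and the integral of all errors over
$s\ge L/\Omega$ are $O(1/L)$. By \eqref{eq duhamel}, on this half line the
true evolution of $\chi f$ is $\approx$ $\chi$ times the evolution of $f$
with the Hamiltonian $D\sigma_3+E$.

Substitute $s=2\zeta/(1-\zeta^2)$ into the equation given by the upper left
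entry of \eqref{eq E out}. By \eqref{eq CT}, after removing a scalar factor
of modulus $1$, we obtain
\begin{equation}\label{eq ckz}
\ii\frac{d\psi}{d\zeta}=\Bigl(\frac{\sA}{\zeta}
+\frac{\gamma\sP}{1-\zeta}-\frac{\gamma\,\ve_1\sP\ve_1}{1+\zeta}\Bigr)\psi,
\qquad\sA=2\hbar bb^*-\beta\ve_1,\quad\gamma=\hbar kN .
\end{equation}
Let $\psi_\mu\in\cE_\mu$ be the solution on $(0,1)$ with
$\psi_\mu\sim(1-\zeta)^{\ii\gamma}h_\mu$ as $\zeta\to1$. Define the unit
vector $u$ by $\psi_\mu\sim\zeta^{-\ii\sA}u$ as $\zeta\to0$. Let $\mathsf y$
be the operator which equals $q^{bb^*-1}$ where $\ve_1=1$, and $aq^{bb^*-1}$
where $\ve_1=-1$.

\medskip

{\bf A proof of Theorem \ref{thm integral} (2).}
We compute $Y_R(t)\Phi^+_\mu(t)$ by following the solution from $z=R$ to
$z=1/R$, applying $\Pi$, and returning to $z=R$. At $s=L/\Omega$ the
solution is $\approx(\chi\psi_\mu,0)$, up to a phase which cancels on the
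way back.

For $r=\Omega s\in(0,L]$, the Hamiltonian with respect to $r$ is
\[
\Bigl(\frac r2-\frac{\beta\ve_1}{r}\Bigr)\sigma_3+W(1)+O(\Omega^{-1}),
\]
uniformly in $r$. Let $f\in\cE_\mu$ be a joint eigenvector of $\ve_1$ and
$bb^*$, with $bb^*f=(\ell+1)f$. On the plane spanned by $(f,0)$ and
$(0,b^*f)$, the main part is the system in Lemma \ref{lem two} (3), with
$\kappa=\beta\ve_1$ and $e^{-\pi g^2}=q^{\ell+1}$. Consequently, the
projection $(1+\ve_1\sigma_3)/2$, transported from $r=0$ to $r=L$, has upper
left entry $\approx$
\[
\frac{q^{\ell+1}-a}{1-a}\quad(\ve_1=1),\qquad
1-\frac{1-aq^{\ell+1}}{1-a}=\frac{aq^{\ell+1}-a}{1-a}\quad(\ve_1=-1).
\]
So when we come back to $s=L/\Omega$, the first component is
$\approx\chi(1-a)^{-1}(q\mathsf y-a)\psi_\mu$. Up to the same error, the
second component lies in $\chi b^*\cE_\mu$.

From there to $z=R$ the two components evolve separately, and the first one
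evolves by the unitary propagator of \eqref{eq ckz} in $\cE_\mu$. The map
$\iota^*$ discards the second component and projects the first onto $h_\mu$,
by Lemma \ref{lem block} (1). Since $\mathsf y$ commutes with $\sA$, we have
$\langle\psi_\mu,\mathsf y\psi_\mu\rangle\to\langle u,\mathsf yu\rangle$ as
$\zeta\to0$. Hence
\[
\bigl((1-a)Y_R(t)+a\bigr)\Phi^+_\mu(t)\approx
q\,\langle u,\mathsf yu\rangle\,\Phi^+_\mu(t).
\]
The norm is weakly lower semicontinuous, so we may replace $Y_R(t)$ by
$Y(t)$. The assertion follows from \eqref{eq J} and Lemma \ref{lem trace}
below. \qed

\begin{lem}\label{lem trace}
We have $\langle u,\mathsf yu\rangle=\tau^{N-1}[N]^{-1}e_1(y(\mu))$.
\end{lem}

\begin{proof}
All residues of \eqref{eq ckz} are Hermitian, so its singular points are
nonresonant. Let $F=(1+O(\zeta))\zeta^{-\ii\sA}$ be the fundamental solution
on $\cE_\mu$, which is unitary on $(0,1)$. Let $F_+$ and $F_-$ be its
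continuations to the upper and the lower half plane. Near $\zeta=1$ we have
$F=(1+O(1-\zeta))(1-\zeta)^{\ii\gamma\sP}S$, where $S$ is unitary and
$Su=h_\mu$. Hence on $(1,\infty)$
\[
F_+=F_-M_1,\qquad
M_1=S^{-1}e^{2\pi\gamma\sP}S=1+(\tau^{-N}-1)uu^*.
\]

The map $\psi(\zeta)\mapsto\ve_1\psi(e^{-\ii\pi}\zeta)$ preserves
\eqref{eq ckz}. Comparing the expansions at $0$, we get
\[
\ve_1F_-(e^{-\ii\pi}\zeta)=F_+(\zeta)M_0,\qquad
M_0=\ve_1e^{-\pi\sA}=qe^{\pi\beta}\mathsf y .
\]
So on the solutions in $|\zeta|>1$, this map has the matrix $M_1M_0$ with
respect to the continuation of $F_-$ across $(1,\infty)$. There is also a
fundamental solution $(1+O(1/\zeta))\zeta^{-\ii\sA_\infty}$ at infinity,
where by \eqref{eq CT}
\[
\sA_\infty=\sA-\gamma\sP-\gamma\,\ve_1\sP\ve_1
=2\hbar(b^*b+1-k)-\beta\ve_1 .
\]
With respect to it, the same map has the matrix $\ve_1e^{-\pi\sA_\infty}$.
Equality of the traces gives
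\[
(\tau^{-N}-1)\langle u,M_0u\rangle
=\operatorname{tr}\bigl(\ve_1e^{-\pi\sA_\infty}\bigr)-\operatorname{tr}M_0 .
\]
By Lemma \ref{lem block} (1) and \eqref{eq tel}, the right hand side is
$qe^{\pi\beta}(\tau^{-1}-1)\,e_1(y(\mu))$. Since
$(\tau^{-1}-1)/(\tau^{-N}-1)=\tau^{N-1}/[N]$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
W.~A.~Al-Salam and L.~Carlitz,
Some orthogonal $q$-polynomials,
{\em Math. Nachr.} {\bf 30} (1965), 47--61

\bibitem{BDF}
T.~H.~Baker, C.~F.~Dunkl and P.~J.~Forrester,
Polynomial eigenfunctions of the Calogero--Sutherland--Moser models with
exchange terms,
Calogero--Moser--Sutherland models (Montr\'eal, 1997), 37--51, Springer (2000)

\bibitem{BF}
T.~H.~Baker and P.~J.~Forrester,
Multivariable Al-Salam \& Carlitz polynomials associated with the type $A$
$q$-Dunkl kernel,
{\em Math. Nachr.} {\bf 212} (2000), 5--35, arXiv:q-alg/9706006

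\bibitem{BCR}
M.~Bertola, M.~Cafasso and V.~Rubtsov,
Noncommutative Painlev\'e equations and systems of Calogero type,
{\em Comm. Math. Phys.} {\bf 363} (2018), 503--530

\bibitem{Do}
J.~D.~Dollard,
Asymptotic convergence and the Coulomb interaction,
{\em J. Math. Phys.} {\bf 5} (1964), 729--738

\bibitem{DX}
C.~F.~Dunkl and Y.~Xu,
Orthogonal polynomials of several variables, second edition,
Cambridge University Press (2014)

\bibitem{FN}
H.~Flaschka and A.~C.~Newell,
Monodromy- and spectrum-preserving deformations I,
{\em Comm. Math. Phys.} {\bf 76} (1980), 65--116

\bibitem{IT}
A.~P.~Itin and P.~T\"orm\"a,
Dynamics of quantum phase transitions in Dicke and Lipkin--Meshkov--Glick
models, arXiv:0901.4778

\bibitem{IK}
A.~R.~Its and A.~A.~Kapaev,
The method of isomonodromy deformations and connection formulas for the
second Painlev\'e transcendent,
{\em Math. USSR-Izv.} {\bf 31} (1988), 193--207

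\bibitem{JNS}
M.~Jimbo, H.~Nagoya and J.~Sun,
Remarks on the confluent KZ equation for $\mathfrak{sl}_2$ and quantum
Painlev\'e equations,
{\em J. Phys. A: Math. Theor.} {\bf 41} (2008), 175205

\bibitem{KS}
F.~Knop and S.~Sahi,
A recursion and a combinatorial formula for Jack polynomials,
{\em Invent. Math.} {\bf 128} (1997), 9--22

\bibitem{Mac}
I.~G.~Macdonald,
Symmetric functions and Hall polynomials, second edition,
Oxford University Press (1995)

\bibitem{Maz}
M.~Mazzocco,
Confluences of the Painlev\'e equations, Cherednik algebras and $q$-Askey
scheme, {\em Nonlinearity} {\bf 29} (2016), 2565--2608

\bibitem{MB}
F.~Mobasheramini and M.~Bertola,
Quantization of Calogero--Painlev\'e system and multi-particle quantum
Painlev\'e equations II--VI, {\em SIGMA} {\bf 17} (2021), 081

\bibitem{N}
H.~Nagoya,
Hypergeometric solutions to Schr\"odinger equations for the quantum
Painlev\'e equations, {\em J. Math. Phys.} {\bf 52} (2011), 083509

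\bibitem{Si}
N.~A.~Sinitsyn,
Multivariable Painlev\'e-II equation: connection formulas for arbitrary
system size, arXiv:2609.14996

\bibitem{SYCPS}
N.~A.~Sinitsyn, E.~A.~Yuzbashyan, V.~Y.~Chernyak, A.~Patra and C.~Sun,
Integrable time-dependent quantum Hamiltonians,
{\em Phys. Rev. Lett.} {\bf 120} (2018), 190402

\bibitem{St1}
J.~V.~Stokman,
Multivariable big and little $q$-Jacobi polynomials,
{\em SIAM J. Math. Anal.} {\bf 28} (1997), 452--480

\bibitem{St2}
J.~V.~Stokman,
On $BC$ type basic hypergeometric orthogonal polynomials,
{\em Trans. Amer. Math. Soc.} {\bf 352} (2000), 1527--1579,
arXiv:q-alg/9707005

\bibitem{Su}
B.~I.~Suleimanov,
The Hamiltonian structure of Painlev\'e equations and the method of
isomonodromic deformations,
{\em Differential Equations} {\bf 30} (1994), 726--732

\bibitem{T}
K.~Takasaki,
Painlev\'e--Calogero correspondence revisited,
{\em J. Math. Phys.} {\bf 42} (2001), 1443--1473

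\bibitem{TSCS}
B.~Tyagi, F.~Suzuki, V.~A.~Chernyak and N.~A.~Sinitsyn,
Asymmetry amplification by a nonadiabatic passage through a critical point,
arXiv:2408.15897

\bibitem{X}
X.~Xu,
Quantum Stokes matrices and quantum Riemann--Hilbert--Birkhoff maps,
arXiv:2606.31809

\bibitem{ZZ}
A.~Zabrodin and A.~Zotov,
Quantum Painlev\'e--Calogero correspondence, arXiv:1107.5672

\end{thebibliography}
\end{document}
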